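\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}

\title{On the growth of likelihood ratios and exact minimax rates in the estimation of deep ReLU networks and other polyhedral models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a regular parametric model the likelihood ratio statistic converges in distribution and the squared estimation error has order $1/n$. Networks with rectified linear unit (ReLU) activation are neither regular nor analytic, and the known general bounds for them leave a factor $\log n$ undecided.

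In this article we prove that exactly three behaviours are possible. For every deep ReLU architecture, every compact semi-algebraic parameter set, and every true parameter, the likelihood ratio statistic in Gaussian regression converges in distribution, has exact order $\log\log n$, or has exact order $\log n$. The least squares error behaves accordingly. The minimax risk of every infinite bounded polyhedral regression model has order $1/n$, $(\log\log n)/n$, or $(\log n)/n$. We determine the case for all fully connected architectures and for max-affine regression. We also close the logarithmic gap in the estimation of a convex polytope with at most $r\ge d+2$ vertices from uniform samples in dimension $d\ge 2$: the minimax rate is $(\log\log n)/n$.

Our starting point is the fact, used by Jentzen and Riekert to study gradient flows, that integration over parameter-dependent polyhedra yields semi-algebraic functions. We combine it with a trichotomy for the local covering numbers of semi-algebraic pseudometrics.
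\end{abstract}

\tableofcontents

\section{Introduction and main results}

Fix a ReLU network and fit it to $n$ noisy observations of a function that it can represent. Covering arguments bound the likelihood ratio statistic, and $n$ times the squared error, by $O(\log n)$; see, e.g., \cite{SH}. Is this logarithm really present, and what else can take its place? To our knowledge this problem has been open for deep ReLU networks. We solve it for every architecture and every true parameter.

Earlier work covers regular or analytic models and particular irregular ones. Drton \cite{Dr} obtains limit laws for semi-algebraic submodels of regular models. Watanabe \cite{Wa} obtains the order $1/n$ for maximum likelihood in analytic models with compact parameter set. His theory does not apply to ReLU networks, as noted in \cite{MW,NW}. Hartigan \cite{Ha} discovered that likelihood ratios can diverge and conjectured the order $\log\log n$ for a normal mixture; see \cite{LS} for the precise asymptotics. Fukumizu \cite{Fu} proved a lower bound of order $\log n$ for shallow sigmoidal networks with two redundant units and unbounded weights. The closest results on minimax rates are those of Gao, Han, and Zhang \cite{GHZ} and Shen, Han, and Han \cite{SHH}. They exhibit the factor $\log\log n$ for univariate splines with free knots, and the latter paper locates a transition from $\log\log n$ to $\log n$. We show that these factors exhaust the possibilities in every dimension and at every depth.

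Jentzen and Riekert \cite{JR}, extending \cite{EJRW}, proved that the population risk of a deep ReLU network is semi-algebraic for piecewise polynomial data. They deduced a \L ojasiewicz inequality and the convergence of bounded gradient flow trajectories. We apply their integration argument to the distance between \emph{two} networks. The model then becomes a semi-algebraic pseudometric space, whose local covering numbers we classify. That local covering numbers govern statistical rates goes back to Le Cam \cite{LC} and Birg\'e \cite{Bi}. Topological aspects of definable metric spaces are studied by Walsberg \cite{Wal}.

We now present four results. Throughout, $n\ge16$, and $a_n\asymp b_n$ means that $a_n/b_n$ is eventually bounded above and below by positive constants. Constants $c,C>0$ may change from line to line and may depend on the model.

\begin{definition}[Polyhedral families]\label{def:poly}
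Let $W\subseteq\R^m$ be semi-algebraic. A family $(f_w)_{w\in W}$ of functions on $[0,1]^d$ is \emph{polyhedral} if
\[
f_w(x)=\sum_{i=1}^kP_i(w,x)\prod_{j=1}^k\mathbf 1_{[0,\infty)}\big(A_{ij}(w,x)\big),
\]
where the $P_i$ are polynomials in $x$, the $A_{ij}$ are affine in $x$, and all coefficients are semi-algebraic functions of $w$. A single function of this form is \emph{piecewise polynomial}.
\end{definition}

A \emph{ReLU network} with hidden widths $\ell_1,\dots,\ell_L$, $L\ge0$, is a function $f_w=T_{L+1}\circ\sigma\circ T_L\circ\dots\circ\sigma\circ T_1\colon\R^d\to\R$. Here the $T_i$ are affine, $T_i$ has values in $\R^{\ell_i}$ for $i\le L$, $w$ collects their coefficients, and $\sigma(t)=\max\{t,0\}$ acts componentwise. Summing over activation patterns shows that such networks form a polyhedral family; cf.\ \cite[Section 4]{JR}.

\begin{setting}\label{set:reg}
Let $\mu$ be a probability measure on $[0,1]^d$ with piecewise polynomial density, let $\|\cdot\|$ be the norm of $L^2(\mu)$, and let $(f_w)_{w\in W}$ be a uniformly bounded polyhedral family. Under $\Prob_w$ we observe $(X_i,Y_i)_{i\le n}$ with $Y_i=f_w(X_i)+\xi_i$, where the variables $X_i\sim\mu$ and $\xi_i\sim N(0,1)$ are all independent.
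\end{setting}

\subsection{Likelihood ratios for deep ReLU networks}

\begin{theorem}\label{thm:lr}
Assume Setting~\ref{set:reg}. Suppose that the $f_w$ are ReLU networks of a fixed architecture, that $W$ is compact, and that the density of $\mu$ is bounded away from zero. Let $w_0\in W$, let $\hat w_n\in W$ be a least squares estimator, and put
\[
\Lambda_n=\sum_{i=1}^n(Y_i-f_{w_0}(X_i))^2-\sum_{i=1}^n(Y_i-f_{\hat w_n}(X_i))^2,
\qquad R_n=n\|f_{\hat w_n}-f_{w_0}\|^2 .
\]
Then exactly one of the following holds under $\Prob_{w_0}$:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda_n$ converges in distribution and $(R_n)$ is tight;
\item for some $C$, both $\Lambda_n$ and $R_n$ lie in $[C^{-1}\log\log n,\,C\log\log n]$ with probability tending to one;
\item for some $C$, both $\Lambda_n$ and $R_n$ lie in $[C^{-1}\log n,\,C\log n]$ with probability tending to one.
\end{enumerate}
\end{theorem}

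The statistic $\Lambda_n$ is twice the log-likelihood ratio. No identifiability or genericity of $w_0$ is required. The set $W$ may encode sparsity, weight sharing, or Euclidean norm constraints. We do not determine the constants in (ii) and (iii), nor prove that the normalized statistics converge there. The proof is in Section~\ref{sec:lr}.

\subsection{Minimax rates for polyhedral models}

\begin{theorem}\label{thm:mm}
Assume Setting~\ref{set:reg}, and suppose that the family contains infinitely many distinct elements of $L^2(\mu)$. Then, for one of the sequences $h_n=1$, $h_n=\log\log n$, $h_n=\log n$,
\[
\inf_{\hat f}\sup_{w\in W}\E_w\|\hat f-f_w\|^2\asymp\frac{h_n}{n},
\]
where the infimum is over all estimators.
\end{theorem}

Here $W$ need not be compact and the $f_w$ need not be continuous. The theorem thus covers bounded networks with unbounded weights, as well as multivariate splines on free polyhedral partitions of bounded complexity. It is proved in Section~\ref{sec:mm}.

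\subsection{Fully connected networks and max-affine regression}

\begin{theorem}\label{thm:class}
Let $\mu$ be uniform on $[0,1]^d$ and let $W=[-B,B]^m$ with $B\ge1$. For fully connected ReLU networks, Theorem~\ref{thm:mm} holds with
\begin{enumerate}[label=(\roman*)]
\item $h_n=1$ if $L=0$;
\item $h_n=\log\log n$ if $L\ge1$ and $\ell_1=\dots=\ell_L=1$, or if $L=1$ and $\ell_1=2$;
\item $h_n=\log n$ for every other architecture.
\end{enumerate}
At $w_0=0$ the case of Theorem~\ref{thm:lr} with the same number holds. For maxima of $k\ge2$ affine functions with coefficients in $[-B,B]$, Theorem~\ref{thm:mm} holds with $h_n=\log\log n$.
\end{theorem}

In particular, all three cases occur. For ReLU networks, bounding the weights does not in general restore the order $1/n$ of the analytic theory. The proof is in Section~\ref{sec:class}.

\subsection{Estimation of convex polytopes}

Let $\mathcal P_r$ be the set of convex polytopes in $\R^d$ with nonempty interior and at most $r$ vertices, and write $|\cdot|$ for volume. Brunel \cite{Br} studied the estimation of $P\in\mathcal P_r$ from $n$ independent uniform points in $P$. He obtained the rate $(\log n)/n$ and showed that it is optimal up to a logarithmic factor; see also the survey \cite{Br2}. The true rate is the middle one of the three above.

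\begin{theorem}\label{thm:poly}
Let $d\ge2$ and $r\ge d+2$. Then
\[
\inf_{\hat P}\sup_{P\in\mathcal P_r}\E_P\frac{|\hat P\triangle P|}{|P|}\asymp\frac{\log\log n}{n}.
\]
The rate is attained by a polytope of least volume in $\mathcal P_r$ that contains the sample.
\end{theorem}

The proof, in Section~\ref{sec:poly}, uses the geometric estimate behind Theorem~\ref{thm:class}(ii). It does not need the general trichotomy.

\section{Semi-algebraic distances in polyhedral models}

In this section we show that the distance in Setting~\ref{set:reg} is semi-algebraic. We use the following standard facts; see \cite{BCR}.
\begin{enumerate}[label=(S\arabic*)]
\item Sets defined by first-order formulas from semi-algebraic data are semi-algebraic. In particular, suprema over semi-algebraic families are semi-algebraic. A semi-algebraic family of nonempty sets has a semi-algebraic selection.
\item In a semi-algebraic family of functions on subsets of $\R$, each domain splits into a bounded number of points and open intervals on which the function is monotone. The endpoints can be chosen semi-algebraic in the parameter.
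\item A real-valued semi-algebraic function of $\varepsilon\in(0,1]$ is $O(\varepsilon^{-C})$ as $\varepsilon\to0$. Either it has a finite limit, or its absolute value is at least $\varepsilon^{-c}$ for some $c>0$ and all small $\varepsilon$.
\end{enumerate}

The next lemma is the integration result of \cite[Section 4]{EJRW} and \cite[Section 4]{JR}, with semi-algebraic coefficients. We recall its proof.

\begin{lemma}\label{lem:int}
If $(f_w)$ is polyhedral, then $w\mapsto\int_{[0,1]^d}f_w(x)\,dx$ is semi-algebraic.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
It suffices to show that integration in $x_d$ gives a polyhedral family in $x'=(x_1,\dots,x_{d-1})$. Consider one summand. Partition $W$ by the signs of the coefficients of $x_d$ in the $A_{ij}$. On each part, every constraint either does not involve $x_d$, or bounds $x_d$ from one side by an affine function of $x'$. Add the bounds $0$ and $1$.

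Now distinguish which lower bound is largest, which upper bound is smallest, and whether these two are in the right order, breaking ties by index. These are affine inequalities in $x'$. Strict inequalities are allowed, since $\mathbf 1_{\{A>0\}}=1-\mathbf 1_{\{-A\ge0\}}$. In each case the integral is zero or the difference of a polynomial antiderivative at two affine functions of $x'$. It is therefore a polynomial in $x'$ with semi-algebraic coefficients.
\end{proof}

For a subset $A$ of a pseudometric space, let $N(A,\eta)$ be the least number of sets of diameter at most $\eta$ that cover $A$.

\begin{cor}\label{cor:dist}
Assume Setting~\ref{set:reg}. Then $D(w,w')=\|f_w-f_{w'}\|$ is semi-algebraic on $W\times W$. Moreover, there is a constant $C$ such that, whenever $A\subseteq W$, $w_0\in W$, and $F$ is a measurable function with $0<\|F\|<\infty$ and $|f_w-f_{w_0}|\le F$ for all $w\in A$,
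\begin{equation}\label{eq:vc}
N(A,\delta\|F\|)\le C\delta^{-C}\qquad(0<\delta\le1).
\end{equation}
In particular, $N(W,\eta)\le C\eta^{-C}$ for $0<\eta\le1$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
Polyhedral families are closed under sums and products, so Lemma~\ref{lem:int} applies to $D^2$. The subgraphs of the functions $f_w-f_{w'}$ form a semi-algebraic family and hence have finite Vapnik--Chervonenkis (VC) dimension \cite{GJ}. Inequality \eqref{eq:vc} is the covering bound for VC-subgraph classes \cite[Theorem 2.6.7]{VW}. For the last claim take $F$ constant.
\end{proof}

\section{Local covering numbers of semi-algebraic pseudometrics}

In this section we prove the geometric trichotomy, Theorem~\ref{thm:tri}. We first construct nets on curves in Lemma~\ref{lem:curve}, and then argue by induction on the dimension.

\subsection{Framework and statement}

\begin{setting}\label{set:metric}
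Let $W\subseteq\R^m$ be semi-algebraic and let $D$ be a semi-algebraic pseudometric on $W$ with $N(W,\eta)\le C\eta^{-C}$ for $0<\eta\le1$. Let $W_0\subseteq W$ be nonempty and semi-algebraic, let $B(w,\varepsilon)$ denote the closed $D$-ball, and put
\[
\cN(\varepsilon,\delta)=\sup_{w\in W_0}N\big(B(w,\varepsilon),\delta\varepsilon\big)\qquad(0<\varepsilon,\delta\le1).
\]
Let $H_1(\varepsilon)=1$, $H_2(\varepsilon)=\log(e/\varepsilon)$, and $H_3(\varepsilon)=1/\varepsilon$. Call $H_i$ \emph{attained} if there are $c,\delta_0\in(0,1]$ such that
\begin{equation}\label{eq:low}
\cN(\varepsilon,\delta_0)\ge cH_i(\varepsilon)^c\quad\text{for all sufficiently small }\varepsilon.
\end{equation}
The function $H_1$ is always attained. Let $H$ be the attained function of largest index.
\end{setting}

\begin{theorem}\label{thm:tri}
Assume Setting~\ref{set:metric}. Then there is a constant $C$ such that
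\begin{equation}\label{eq:up}
\cN(\varepsilon,\delta)\le C\big(H(\varepsilon)/\delta\big)^C\qquad(0<\varepsilon,\delta\le1).
\end{equation}
\end{theorem}

After a semi-algebraic change of coordinates we may assume that $W\subseteq(0,1)^m$. A \emph{local family of dimension $k$} consists of points $w_q\in W_0$, radii $\varepsilon_q\in(0,1]$, sets $X_q\subseteq(0,1)^k$, and maps $\pi_q\colon X_q\to B(w_q,\varepsilon_q)$, all jointly semi-algebraic with a parameter $q$. We give $X_q$ the pseudometric
\[
D_q(t,t')=\varepsilon_q^{-1}D(\pi_q(t),\pi_q(t')).
\]
Thus $N(X_q,\delta)\le\cN(\varepsilon_q,\delta)$. In the rest of this section, constants may depend on the family but not on $q$.

\subsection{Nets on curves}

\begin{lemma}\label{lem:count}
Consider a local family of dimension one and let $0<\eta\le1$. If $X_q$ contains $M$ pairwise disjoint intervals of $D_q$-diameter greater than $\eta$, then $M\le C\cN(\varepsilon_q,\eta/2)$.
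\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Cover $X_q$ by at most $\cN(\varepsilon_q,\eta/2)$ balls of $D_q$-radius $\eta/2$. By (S2), each ball has at most $C$ boundary points as a subset of $\R$. Each of the $M$ intervals meets some ball without being contained in it. It therefore contains one of these boundary points.
\end{proof}

\begin{lemma}\label{lem:curve}
Assume $H\ne H_3$ and consider a local family of dimension one. There exist finitely many partially defined semi-algebraic functions $\gamma_j(q,\delta,y)\in X_q$ and finite sets $Y(\varepsilon,\delta)\subseteq\R$ with
\[
\#Y(\varepsilon,\delta)\le C\big(H(\varepsilon)/\delta\big)^C
\]
and the following property. For all $q$ and $\delta\in(0,1]$, every point of $X_q$ is within $D_q$-distance $\delta$ of some $\gamma_j(q,\delta,y)$ with $y\in Y(\varepsilon_q,\delta)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
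For $\eta\in(0,1]$ and $t\in X_q$, let $s(t)$ be the supremum of all $u\ge0$ such that $(t-u,t+u)\subseteq X_q$ and $D_q(t,\cdot)\le\eta$ on this interval. Split $X_q$ by (S2) into points and open intervals on which $s$ is monotone. The points go into the net. Bisect each interval. After a translation and possibly a reflection, it remains to treat $(0,b]$, where $(0,2b)\subseteq X_q$ and $s$ is monotone on $(0,2b)$. All suprema below run over these boundedly many half-intervals as well.

\emph{Step 1: Resolution within one dyadic scale.} Suppose that $t\in(0,b]$ and $s(t)<t/K$. By monotonicity, $s<t/K$ throughout $(0,t)$ or throughout $(t,2t)$. That interval contains $\lfloor K/2\rfloor$ disjoint open intervals of length $2t/K$. Each has $D_q$-diameter greater than $\eta$, by the definition of $s$ at its midpoint. Lemma~\ref{lem:count} gives
\[
\overline K(\varepsilon,\eta):=\sup\{t/s(t):\varepsilon_q=\varepsilon,\ t\in(0,b]\}\le C\cN(\varepsilon,\eta/2).
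\]
Empty suprema are set to zero. The function $\overline K$ is semi-algebraic.

Fix $\eta$. If $\overline K(\cdot,\eta)$ were unbounded near zero, then (S3) would show that $H_3$ is attained. Away from zero it is bounded by the covering assumption. Hence $\sup_\varepsilon\overline K(\varepsilon,\eta)$ is finite and semi-algebraic in $\eta$. By (S3) there are $\eta_0,C$ such that
\begin{equation}\label{eq:step}
s(t)\ge\kappa t,\qquad\kappa=\eta^C/C\le1,\qquad\text{for }t\in(0,b],\ \eta\le\eta_0.
\end{equation}

\emph{Step 2: Calm intervals.} Call $t\in(0,b]$ \emph{calm} if $[t/2,t]$ has $D_q$-diameter at most $\eta$, and \emph{active} otherwise. By (S2), $(0,b]$ splits into boundedly many points and intervals, each entirely calm or entirely active. Again the points go into the net.

For $\lambda\ge1$, let $\Omega(\lambda)$ be the supremum of $D_q(t,t')/\eta$ over all $q$, all $\eta$, and all $t\le t'\le\lambda t$ in a common calm interval. The triangle inequality along $t',t'/2,t'/4,\dots$ gives $\Omega(\lambda)\le1+\log_2\lambda$. But $\Omega$ is semi-algebraic and nondecreasing, so (S3) forces it to be bounded. Thus every calm interval has $D_q$-diameter at most $C_1\eta$, for a constant $C_1\ge1$. We put its midpoint into the net.

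\emph{Step 3: Active intervals.} Let $\alpha<\beta$ be the endpoints of an active interval. Choose points $t$ in it with successive ratios $4$ and apply Lemma~\ref{lem:count} to the intervals $[t/2,t]$. This gives $\alpha>0$ and
\begin{equation}\label{eq:range}
\log(\beta/\alpha)\le C\cN(\varepsilon_q,\eta/2).
\end{equation}
Let $\overline L(\varepsilon,\eta)$ be the supremum of $\beta/\alpha$ over all active intervals with $\varepsilon_q=\varepsilon$. It is semi-algebraic. By \eqref{eq:range} and the covering assumption, it is bounded on $[u,1]^2$ for each $u>0$. Applying (S3) to its supremum on that square gives $\overline L(\varepsilon,\eta)\le C(\varepsilon\eta)^{-C}$.

If $H=H_1$, we can say more. For fixed $\eta$, the function $\overline L(\cdot,\eta)$ is bounded near zero, since otherwise (S3) and \eqref{eq:range} would show that $H_2$ is attained. As in Step 1, it follows that $\overline L(\varepsilon,\eta)\le C\eta^{-C}$ for $\eta\le\eta_0$, after decreasing $\eta_0$.

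In both cases, $\log(\beta/\alpha)\le CH(\varepsilon_q)/\eta$. By \eqref{eq:step}, every point of the active interval is therefore within $D_q$-distance $\eta$ of a point $\beta y$ with
\[
y\in\big\{(1+\kappa/2)^{-i}:0\le i\le CH(\varepsilon_q)/(\eta\kappa)\big\}.
\]
This set depends only on $\varepsilon_q$ and $\eta$. Taking $\eta=\min\{\delta/C_1,\eta_0\}$ and undoing the translations and reflections gives the required functions $\gamma_j$ and sets $Y$.
\end{proof}

\subsection{Induction on the dimension}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
If $H=H_3$, then \eqref{eq:up} follows from the covering assumption. Suppose that $H\ne H_3$. We prove by induction on $k$ that every local family of dimension $k$ satisfies
\begin{equation}\label{eq:ind}
N(X_q,\delta)\le C\big(H(\varepsilon_q)/\delta\big)^C .
\end{equation}
For $k=0$ this is trivial. For $k\ge1$, the fibres of $X_q$ over points $x'\in(0,1)^{k-1}$ form a local family of dimension one with parameter $(q,x')$. Let $\gamma_j(q,x',\delta,y)$ and $Y$ be given by Lemma~\ref{lem:curve}. For each $j$, the maps
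\[
x'\mapsto\pi_q\big(x',\gamma_j(q,x',\delta,y)\big)
\]
define a local family of dimension $k-1$ with parameter $(q,\delta,y)$.

By induction, each of the corresponding graphs in $X_q$ is covered by $C(H(\varepsilon_q)/\delta)^C$ sets of diameter at most $\delta$. The constant does not depend on $(q,\delta,y)$. Every point of $X_q$ is within $\delta$ of one of at most $C(H(\varepsilon_q)/\delta)^C$ such graphs. Multiplying the two bounds estimates $N(X_q,3\delta)$ and proves \eqref{eq:ind}.

Finally, apply \eqref{eq:ind} to $X_{(w,\varepsilon)}=B(w,\varepsilon)$.
\end{proof}

\begin{remark}
It is not enough that $f_w(x)$ be semi-algebraic in $(w,x)$. On $[0,1]$ with Lebesgue measure, consider
\[
f_{a,t}(x)=a\sqrt{t/x}\,\mathbf 1_{[t,1]}(x),\qquad 0\le a\le1,\quad 0<t\le\tfrac12 .
\]
With $u=\log(1/t)\ge u'=\log(1/t')$, the normalized inner product of two nonzero members is $\sqrt{u'/u}$. Members of norm comparable to $\varepsilon$ exist for $u$ up to order $\log(1/\varepsilon)$. Hence, for fixed small $\delta$, the local covering number at the zero function has order $\log\log(1/\varepsilon)$. Theorem~\ref{thm:tri} excludes this order. The absence of logarithms in Lemma~\ref{lem:int} is thus essential.
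\end{remark}

\section{Minimax rates for polyhedral models}\label{sec:mm}

In this section and the next we translate Theorem~\ref{thm:tri} into statistics. It applies by Corollary~\ref{cor:dist}. Put $h_n=1$, $\log\log n$, or $\log n$ according as $H=H_1$, $H_2$, or $H_3$. We record two consequences.

First, for $w\in W_0$, $\varepsilon\ge n^{-1/2}$, and $0<\delta\le1$,
\begin{equation}\label{eq:ent}
\log N\big(B(w,\varepsilon),\delta\varepsilon\big)\le C\big(h_n+\log(1/\delta)\big).
\end{equation}
For $\varepsilon\le1$ this is \eqref{eq:up}, and for $\varepsilon>1$ it follows from the global covering bound.

Second, suppose that $H\ne H_1$. By \eqref{eq:low}, for large $n$ and $n^{-1/2}\le\varepsilon\le n^{-1/4}$,
\begin{equation}\label{eq:pack}
\text{some }B(w,\varepsilon),\ w\in W_0,\text{ contains at least }e^{ch_n}\text{ points at mutual distance}\ge c\varepsilon.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mm}]
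Take $W_0=W$.

\emph{Upper bound.} Let $\eta^2=Ah_n/n$ with a large constant $A$. Let $S$ be a maximal subset of the model with mutual distances greater than $\eta$, and let $\hat f$ minimize the residual sum of squares over the finite set $S$. Fix the true function $f_0$ and choose $f_*\in S$ with $\|f_*-f_0\|\le\eta$. For $f\in S$ put $g=f-f_0$, $g_*=f_*-f_0$, and
\[
U=(Y_1-f(X_1))^2-(Y_1-f_*(X_1))^2 .
\]
Integrating out $\xi_1$ and using $(g-g_*)^2\le2g^2+2g_*^2$ and uniform boundedness, we get
\[
\E e^{-U/8}\le\int e^{-g^2/16+3g_*^2/16}\,d\mu\le1-c\|g\|^2+C\eta^2 .
\]
Hence there is an integer $K$ such that, if $\|g\|\ge K\eta$, then $f$ fits the data at least as well as $f_*$ with probability at most $e^{-cn\|g\|^2}$.

By \eqref{eq:ent}, at most $j^Ce^{Ch_n}$ points of $S$ lie within $j\eta$ of $f_0$. Therefore
\[
\E\|\hat f-f_0\|^2\le K^2\eta^2+\eta^2\sum_{j\ge K}(j+1)^{C+2}e^{Ch_n-cAj^2h_n}\le C\eta^2
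\]
when $A$ is large enough.

\emph{Lower bound.} The Kullback--Leibler divergence between the sample distributions for $w$ and $w'$ equals $nD(w,w')^2/2$. If $H\ne H_1$, use \eqref{eq:pack} with $\varepsilon^2=bh_n/n$. The divergences within this set are at most $2bh_n$. For small $b>0$, Fano's inequality \cite[Chapter 2]{Ts} bounds the minimax risk below by $c\varepsilon^2$.

Suppose that $H=H_1$. The model is infinite and totally bounded, so the positive values of $D$ accumulate at zero. They form a semi-algebraic set and thus contain an interval $(0,\varepsilon_0)$. For large $n$ there are two parameters at distance exactly $n^{-1/2}$. Le Cam's two-point inequality \cite[Chapter 2]{Ts} gives the lower bound $c/n$.
\end{proof}

\section{Likelihood ratios for deep ReLU networks}\label{sec:lr}

In this section we work under the assumptions of Theorem~\ref{thm:lr} and take $W_0=\{w_0\}$. We first compare empirical and population norms. We then condition on the design and apply the inequalities of Dudley, Sudakov, and Borell; see \cite{LT,VW}.

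Write $\|g\|_n^2=n^{-1}\sum_ig(X_i)^2$ and $Z_n(g)=n^{-1/2}\sum_i\xi_ig(X_i)$. Let
\[
G(\varepsilon)=\{f_w-f_{w_0}:w\in B(w_0,\varepsilon)\}.
\]
Then $\Lambda_n$ is the maximum of
\begin{equation}\label{eq:obj}
2\sqrt n\,Z_n(g)-n\|g\|_n^2
\end{equation}
over all $g=f_w-f_{w_0}$. It is attained at $\hat g=f_{\hat w_n}-f_{w_0}$. Since $W$ is compact, $f_w(x)$ is Lipschitz in $(w,x)$.

\subsection{Empirical norms and increments}

\begin{lemma}\label{lem:norm}
Let $a=2/(d+2)$ and $\theta_n=n^{-a/4}$. There are events $E_n$, depending only on the design, with $\Prob(E_n)\to1$, on which every $g=f_w-f_{w'}$ satisfies
\begin{equation}\label{eq:norm}
\big|\|g\|_n^2-\|g\|^2\big|\le2\theta_n\big(\|g\|^2+1/n\big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
The Lipschitz bound and the lower bound on the density give $\|g\|^2\ge c\|g\|_\infty^{d+2}$. With $u=\|g\|^2+1/n$, this implies $\|g\|_\infty^2\le Cu^a$. By Bernstein's inequality,
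\[
\Prob\big(\big|\|g\|_n^2-\|g\|^2\big|>\theta_nu\big)\le2e^{-cn\theta_n^2u^{1-a}}\le2e^{-cn^{a/2}} .
\]
Take a union bound over a Euclidean $n^{-2}$-net of $W\times W$, which has polynomial size. Passing from the net to all parameters changes both squared norms by $O(n^{-2})=o(\theta_n/n)$.
\end{proof}

\begin{lemma}\label{lem:mod}
For large $n$, on $E_n$, and for all $\varepsilon\ge n^{-1/2}$ and $0<\delta\le1$,
\[
\E\Big[\sup_{\substack{g,g'\in G(\varepsilon)\\ \|g-g'\|\le\delta\varepsilon}}|Z_n(g)-Z_n(g')|\ \Big|\ X_1,\dots,X_n\Big]
\le C\delta\varepsilon\sqrt{h_n+\log(1/\delta)}+o(n^{-1/2}),
\]
uniformly in $\varepsilon$ and $\delta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mod}]
Conditionally on the design, $Z_n$ is a centred Gaussian process with canonical metric $\|\cdot\|_n$. Put $r_n=(2\theta_n/n)^{1/2}$. By \eqref{eq:norm}, $\|g-g'\|_n\le2\|g-g'\|+r_n$.

For $\rho\ge3r_n$, the covering number of $G(\varepsilon)$ in $\|\cdot\|_n$ at scale $\rho$ is thus at most $N(B(w_0,\varepsilon),\rho/3)$, to which \eqref{eq:ent} applies. For $\rho<3r_n$ it is at most $(C/\rho)^C$, by Lipschitz dependence on $w$. Dudley's entropy integral up to $2\delta\varepsilon+r_n$ gives the claim, because $r_n\sqrt{\log n}=o(n^{-1/2})$.
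\end{proof}

\subsection{The three cases}

\begin{proof}[Proof of Theorem~\ref{thm:lr}]
The three conclusions are mutually exclusive. We show that $H=H_1,H_2,H_3$ imply (i), (ii), (iii), respectively. In the estimates we condition on a design in $E_n$.

\emph{Step 1: Localization.} For $\varepsilon\ge n^{-1/2}$, Lemma~\ref{lem:mod} bounds the expectation of $\sup_{G(\varepsilon)}Z_n$ by $C\varepsilon\sqrt{h_n}$. The variances on $G(\varepsilon)$ are at most $4\varepsilon^2$. Borell's inequality therefore gives
\begin{equation}\label{eq:sup}
\sup_{G(\varepsilon)}Z_n\le C_0\varepsilon\sqrt{h_n}\quad\text{with probability at least }1-e^{-h_n},
\end{equation}
with $C_0$ independent of $\varepsilon$.

If \eqref{eq:obj} is nonnegative at some $g$ with $\varepsilon/2<\|g\|\le\varepsilon$, then \eqref{eq:norm} implies $Z_n(g)\ge\sqrt n\,\varepsilon^2/16$. When $n\varepsilon^2\ge A_0^2h_n$ with $A_0$ large, Borell's inequality bounds the probability of this by $e^{-cn\varepsilon^2}$. Since \eqref{eq:obj} vanishes at $g=0$, summing over dyadic shells yields
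\begin{equation}\label{eq:loc}
\Prob(R_n>A^2h_n)\le Ce^{-cA^2h_n}+o(1)\qquad(A\ge A_0).
\end{equation}

\emph{Step 2: The cases $H=H_2$ and $H=H_3$.} Here $h_n\to\infty$. By \eqref{eq:loc} and \eqref{eq:sup}, both $R_n$ and $\Lambda_n$ are at most $Ch_n$ with probability tending to one.

Put $\varepsilon=b\sqrt{h_n/n}$ with $b>0$ fixed. By \eqref{eq:norm}, the points in \eqref{eq:pack} remain $c\varepsilon$-separated in $\|\cdot\|_n$, with a smaller constant. The inequalities of Sudakov and Borell give
\[
\sup_{G(\varepsilon)}Z_n\ge c_0\varepsilon\sqrt{h_n}
\]
with probability tending to one, where $c_0>0$ does not depend on $b$. Consequently $\Lambda_n\ge(2c_0b-4b^2)h_n$. Taking $b=c_0/4$ gives $\Lambda_n\ge c_1h_n$ with $c_1>0$.

Now apply \eqref{eq:sup} with $\varepsilon=b'\sqrt{h_n/n}$, where $2C_0b'<c_1$. With probability tending to one, \eqref{eq:obj} is less than $c_1h_n$ throughout $G(\varepsilon)$. Hence $\hat g\notin G(\varepsilon)$, that is, $R_n>b'^2h_n$.

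\emph{Step 3: The case $H=H_1$.} Tightness of $R_n$ is \eqref{eq:loc}. Fix $A\ge A_0$ and $\delta\in(0,1]$. By \eqref{eq:up}, there is a number $M$ such that $B(w_0,\varepsilon)$ has a $\delta\varepsilon$-net of $M$ points, with repetitions allowed, for every $\varepsilon\in(0,1]$. By (S1) we can choose these points as semi-algebraic functions $w_1(\varepsilon),\dots,w_M(\varepsilon)$.

Put $g_j=f_{w_j(\varepsilon)}-f_{w_0}$. The functions $\varepsilon^{-2}\langle g_j,g_k\rangle$ are bounded and, by Corollary~\ref{cor:dist}, semi-algebraic. They therefore converge as $\varepsilon\to0$. Take $\varepsilon=An^{-1/2}$. By \eqref{eq:norm} and polarization, the empirical Gram matrix of the $\sqrt n\,g_j$ converges in probability to a deterministic matrix $\Gamma$. Thus
\[
\Lambda_n^{A,\delta}:=\max_{j\le M}\big(2\sqrt n\,Z_n(g_j)-n\|g_j\|_n^2\big)
\]
converges in distribution to $\max_j(2V_j-\Gamma_{jj})$, where $V\sim N(0,\Gamma)$.

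On $E_n\cap\{R_n\le A^2\}$ we compare $\hat g$ with its nearest net point. Lemmas~\ref{lem:norm} and \ref{lem:mod} bound $\Lambda_n-\Lambda_n^{A,\delta}\ge0$ on this event by a random variable with expectation at most
\[
CA^2\delta\sqrt{\log(e/\delta)}+o(1).
\]
Choose first $A$ large and then $\delta$ small. By \eqref{eq:loc}, the laws of $\Lambda_n$ form a Cauchy sequence in the Prokhorov metric. They therefore converge.
\end{proof}

\section{Fully connected networks and max-affine regression}\label{sec:class}

In this section we identify $H$ for the models of Theorem~\ref{thm:class}. For the upper bound we estimate an envelope of a ball in the model, a method developed in \cite{GK}. The geometric input is a form of the estimate for the wet part of a polytope due to B\'ar\'any and Larman \cite{BL}.

\subsection{Symmetric neighbourhoods in polytopes}

For a convex polytope $P$ and $x\in P$, let $M_P(x)=P\cap(2x-P)$ be the Macbeath region at $x$. It is convex and symmetric about $x$.

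\begin{lemma}\label{lem:mac}
Suppose that $|P|\le1$ and that $P$ is a union of $J$ simplices of dimension $d$. Then, with $C$ depending only on $d$,
\[
\int_P\min\Big\{1,\frac{u}{|M_P(x)|}\Big\}\,dx\le CJu\log^d(e/u)\qquad(0<u\le1).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mac}]
Let $x$ have barycentric coordinates $\beta_0,\dots,\beta_d$ in one of the simplices $\Delta$, with $\beta_0$ the largest. The box $|y_i-\beta_i|\le\beta_i/(d+1)$, $1\le i\le d$, lies in $\Delta$ and is symmetric about $x$. Thus $|M_P(x)|\ge c|\Delta|\prod_{i=0}^d\beta_i$.

Put $\theta=1/\log(e/u)$ and use $\min\{1,v\}\le v^{1-\theta}$. By Dirichlet's integral, the contribution of $\Delta$ is at most
\[
Cu^{1-\theta}|\Delta|^\theta\frac{\Gamma(\theta)^{d+1}}{\Gamma((d+1)\theta)}\le Cu\,\theta^{-d}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:point}
Let $g$ be continuous on a convex polytope $P$. Suppose that its restriction to every segment is convex, or is piecewise affine with at most two kinks. Then, with $C$ depending only on $d$,
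\[
g(x)^2\le\frac{C}{|M_P(x)|}\int_{M_P(x)}g^2\qquad(x\in\operatorname{int}P).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:point}]
By polar coordinates about $x$, it suffices to prove
\[
\varphi(0)^2\le C\int_{-1}^1\varphi(t)^2|t|^{d-1}\,dt
\]
for functions $\varphi$ of either type. If $\varphi$ is convex, then
\[
2\varphi(t)-\varphi(2t)\le\varphi(0)\le\tfrac12(\varphi(t)+\varphi(-t)),
\]
and we average the resulting bound on $\varphi(0)^2$ over $t\in[1/4,1/2]$.

Suppose that $\varphi$ has at most two kinks. If $(0,1/2)$ or $(-1/2,0)$ contains none, use the equivalence of norms on affine functions on that interval. Otherwise there is one kink in each. The values at the kinks are controlled by the affine restrictions to $[1/2,1]$ and $[-1,-1/2]$, and $\varphi(0)$ lies between these two values.
\end{proof}

\subsection{Identification of the rates}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
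Our upper bounds on covering numbers hold at every centre, and our lower bounds hold at the zero function. They therefore identify $H$ both for $W_0=W$ and for $W_0=\{0\}$. If $L=0$, the model lies in a finite-dimensional vector space, so $H=H_1$.

\emph{Step 1: $H_2$ is attained in all other models.} A nonnegative scalar passes through a ReLU layer unchanged by means of one neuron with weight one. Each remaining model thus contains $a\varphi_t$, where $\varphi_t(x)=\sigma(t-x_1)$ and $a,t\in[0,1]$. We have $\|\varphi_t\|^2=t^3/3$. For $t'\le t/4$, the normalized inner product of $\varphi_t$ and $\varphi_{t'}$ is at most $\frac32\sqrt{t'/t}\le\frac34$. Hence the functions
\[
\varepsilon\varphi_t/\|\varphi_t\|,\qquad t=4^{-j}\ge(3\varepsilon^2)^{1/3},
\]
belong to the model and are $\varepsilon/\sqrt2$-separated. Their number has order $\log(1/\varepsilon)$.

\emph{Step 2: $H_3$ is attained in case (iii).} Let $\tau_{u,t}(x)=\sigma(t-|x_1-u|)$. An architecture in case (iii) has a hidden layer of width at least three, or a hidden layer of width at least two that is followed or preceded by another hidden layer. Use, respectively,
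\begin{align*}
\tfrac12\tau_{u,t}&=\tfrac12\sigma(x_1-u+t)-\sigma(x_1-u)+\tfrac12\sigma(x_1-u-t),\\
\tau_{u,t}&=\sigma\big(t-\sigma(x_1-u)-\sigma(u-x_1)\big),\\
\tfrac12\tau_{u,t}&=\tfrac12\sigma(2t-y)-\sigma(t-y),\qquad y=\sigma(x_1-u+t).
\end{align*}
For small $t$ and $u\in[t,1-t]$ all coefficients lie in $[-1,1]$. There are at least $c/t$ such functions with disjoint supports and a common norm $\varepsilon\asymp t^{3/2}$. Hence $H=H_3$.

\emph{Step 3: $H_3$ is not attained in case (ii) or for max-affine functions.} A network with all hidden widths equal to one is an affine function clipped to an interval, by induction on the depth. It has at most two kinks on each line. The same is true of a shallow network of width two. Max-affine functions are convex.

Fix a centre $f_{w_0}$. The cube splits into boundedly many convex polytopes $P$, each with boundedly many facets, on which $f_{w_0}$ is affine. On each of them Lemma~\ref{lem:point} applies to $f_w-f_{w_0}$. The ball $B(w_0,\varepsilon)$ therefore has an envelope $F$ with
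\[
F(x)^2=C\min\{1,\varepsilon^2/|M_P(x)|\}\qquad(x\in\operatorname{int}P),
\]
and with $F$ equal to a large constant on the boundaries of the polytopes. Lemma~\ref{lem:mac} gives $\|F\|^2\le C\varepsilon^2\log^d(e/\varepsilon)$, uniformly in $w_0$. By \eqref{eq:vc}, $\cN(\varepsilon,\delta)\le C(\log(e/\varepsilon)/\delta)^C$. Together with Step 1 this shows that $H=H_2$.
\end{proof}

\section{Estimation of convex polytopes}\label{sec:poly}

In this section we derive the upper bound in Theorem~\ref{thm:poly} from Lemma~\ref{lem:mac}. The lower bound comes from cutting one corner of a simplex in logarithmically many ways.

We use the double sampling inequality \cite[Appendix A2]{BEHW}. Let $\mathcal C$ be a semi-algebraic family of sets, each of probability at least $u\ge8/n$. The probability that some member contains none of $n$ independent sample points is at most
\begin{equation}\label{eq:double}
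2\,\E[\Pi]\,2^{-nu/2},
\end{equation}
where $\Pi$ is the number of traces of $\mathcal C$ on $2n$ independent sample points.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
\emph{Upper bound.} Assume $n>d$. A minimum-volume polytope $\hat P$ exists almost surely. Indeed, the convex hull of the sample contains a ball, so competitors of bounded volume have bounded vertices. By (S1) it can be chosen measurably.

By scaling, assume that $|P|=1$. Since $|\hat P|\le|P|$, we have $|\hat P\triangle P|\le2|P\setminus\hat P|$. The set $P\setminus\hat P$ contains no sample point.

Let $Q\in\mathcal P_r$ and $x\in P\setminus Q$. Some half-space with $x$ on its boundary is disjoint from $Q$, and it contains half of $M_P(x)$. Thus $|M_P(x)|\le2|P\setminus Q|$. It follows that all members of
\[
\mathcal C_u=\{P\setminus Q:Q\in\mathcal P_r,\ u<|P\setminus Q|\le2u\}
\]
lie in $E_u=\{x\in P:|M_P(x)|\le4u\}$. For $8/n\le u\le1$, Lemma~\ref{lem:mac} gives $|E_u|\le Cu\log^dn$, uniformly in $P\in\mathcal P_r$.

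The VC dimension of $\mathcal C_u$ is at most some $V=V(d,r)$ by \cite{GJ}. Hence $\Pi\le(1+Z)^V$, where $Z$ is binomial with parameters $2n$ and $|E_u|$. This gives $\E\Pi\le C(nu\log^dn)^V$. Put $u_j=2^jA(\log\log n)/n$. By \eqref{eq:double},
\[
\E|P\setminus\hat P|\le u_0+C\sum_{j\ge0}u_j\,(nu_j\log^dn)^V2^{-nu_j/2}\le Cu_0
\]
when $A$ is large enough.

\emph{Lower bound.} Let $S$ be a simplex of volume one with barycentric coordinates $\beta_0,\dots,\beta_d$. Under the uniform law on $S$, the pair
\[
(x,y)=\frac{(\beta_1,\beta_2)}{\beta_0+\beta_1+\beta_2}
\]
is uniform on the triangle $x,y\ge0$, $x+y\le1$. Put $M=\lfloor(\log n)/4\rfloor$ and $u=(\log M)/(8n)$. For $1\le j\le M$ let $a_j=4^{-j}$ and $b_j=4^ju$. These numbers lie in $(0,1)$ for large $n$. Define
\[
T_j=\{x/a_j+y/b_j<1\},\qquad P_j=S\setminus T_j .
\]
Then $|T_j|=u$. The set $P_j$ is the intersection of $S$ with a half-space and has $d+2$ vertices. They are the $d$ vertices of $S$ at which $\beta_0=0$ and one point on each of two edges. Hence $P_j\in\mathcal P_r$.

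The part of $T_j$ where $x>a_j/4$ and $y>b_j/4$ has volume $u/4$ and is disjoint from every other $T_i$. Thus $|P_i\triangle P_j|\ge u/2$ for $i\ne j$.

The Kullback--Leibler divergence of the sample law for $P_j$ from the sample law for $S$ is
\[
-n\log(1-u)\le2nu=\tfrac14\log M .
\]
This also bounds the mutual information between a uniformly chosen index $j$ and the sample. By Fano's inequality, every rule for identifying $j$ errs with average probability at least $1/2$ for large $n$. Applying this to the $P_j$ nearest to an arbitrary estimator $\hat P$ gives
\[
\max_{j\le M}\E_{P_j}\frac{|\hat P\triangle P_j|}{|P_j|}\ge\frac u8\asymp\frac{\log\log n}{n}.\qedhere
\]
\end{proof}

\end{document}
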